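\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,enumerate,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\qed}{\hfill $\square$\par\medskip}
\newcommand{\proof}{\noindent\textit{Proof: }}

\begin{document}
\title{The scaling limit of frozen percolation\\ and threshold forest fires in $2D$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let the sites of the triangular lattice become occupied at rate one, and let a cluster freeze when its diameter, or its number of sites, reaches a large threshold. For the diameter rule, Kiss \cite{K15} proved that freezing is confined to the near-critical window. He conjectured that the frozen clusters have a scaling limit, and that this limit is a function of the near-critical ensemble of Garban, Pete and Schramm.

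We prove this conjecture, and identify the limit of the final cluster of a given site. We also obtain the full-plane scaling limit, in the near-critical window, for the volume rule and for the forest-fire process in which large clusters burn and then grow back. In the window, freezing and burning have the same limit.
\end{abstract}

\begin{center}
{\small {\it 2020 Mathematics Subject Classification.} 60K35, 82B43.}
\end{center}

\section{Introduction and statement of main results}
Background on near-critical percolation can be found in \cite{N08} and \cite{W09}. We work on the triangular lattice with mesh $\eta$. Every site carries an independent Poisson clock of rate $1$, so the sites whose clock has rung by time $\log 2$ form a critical configuration. Let $\pi_1(s)$ and $\pi_4(s)$ be the critical probabilities of one open arm, and of four alternating arms, from a site to distance $s$. As in \cite{GPS13,GPS18a} we put
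\[
 w_\eta=\eta^2/\pi_4(1),\qquad v_\eta=\eta^2/\pi_1(1).
\]
From now on `time $\lambda$' means time $\log 2+\lambda w_\eta$, and $X_\lambda$ is the set of sites whose clock has rung by time $\lambda$. The {\em volume} of a set $F$ of sites is $\vol(F)=v_\eta|F|$. Garban, Pete and Schramm \cite{GPS18a} proved that $\Omega_\eta=(X_\lambda)_{\lambda\in\mathbb R}$ has a scaling limit $\Omega$, the {\em near-critical ensemble}.

The {\em size} of a set will be either its diameter for some fixed norm (the diameter rule) or its volume (the volume rule). Fix a threshold $\theta>0$. All sites start vacant, and a vacant site becomes occupied when its clock rings. If its occupied cluster $F$ then has size at least $\theta$, we say that $F$ {\em freezes}. There are three usual conventions for the effect of this:
\begin{enumerate}[(a)]
\item the sites of $F$ and all their neighbours are permanently removed from the process;
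\item only the sites of $F$ are permanently removed;
\item the sites of $F$ become vacant, and can be occupied again.
\end{enumerate}
Convention (a) is frozen percolation, (b) is its version with modified boundary rule, and (c) is the threshold forest fire. For fixed $\eta$ the interaction has finite range, so all these processes are well defined on the whole lattice. We record their history in the point measure
\[
 \Phi_\eta=\sum_{F\text{ freezes at time }\lambda}\delta_{(\lambda,\,F,\,\vol(F))}.
\]
Compact sets carry the Hausdorff metric. Convergence of point measures means convergence of the integral of every bounded continuous function which, for some $K$ and $R$, vanishes unless $\lambda\le K$ and $F$ meets $\Lambda_R=[-R,R]^2$.

Frozen percolation was introduced on the binary tree by Aldous \cite{A00}, and the planar diameter rule by van den Berg, de Lima and Nolin \cite{BLN12}. For that rule, with convention (a), Kiss \cite{K15} showed that freezing only happens at times $\lambda$ of order one. He conjectured that the frozen clusters have a scaling limit which is measurable with respect to $\Omega$.

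Frozen percolation also led van den Berg and Conijn \cite{BC13} to study the volumes of large critical clusters. They proved that these volumes are unlikely to be close to each other, or to a prescribed number. The scaling limit of the critical clusters with their volumes was later found in \cite{CCK}. The volume rule was analysed in \cite{BN17a,BKN18} and the forest fire in \cite{BB06,KMS15,BN22}. These papers give detailed information on the successive freezings around a site, but not a scaling limit of the process. Recent work treats the loop ensemble of near-critical percolation without freezing \cite{Y26}, and the critical window of mean-field frozen percolation \cite{RSY26}. Our main result is the following.

\begin{theorem}\label{thm:main}
For each of the two rules and each $\theta>0$ there is a measurable function $\Phi$ of the near-critical ensemble such that, under each of the conventions (a), (b) and (c),
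\[
 (\Omega_\eta,\Phi_\eta)\longrightarrow(\Omega,\Phi(\Omega))\qquad\text{in law as }\eta\to0 .
\]
The function $\Phi$ is the same for the three conventions. The same limit is obtained with thresholds $\theta_\eta\to\theta$.
\end{theorem}

\noindent\textbf{Remarks:} {\it (i) The limit is not trivial. Every cluster of $X_\lambda$ of size at least $\theta$ contains a cluster that has frozen by time $\lambda$, so $\Phi$ has infinitely many points. Limits for different $\theta$ are related by scaling: a dilation by $a$ multiplies volumes by $a^{91/48}$ and times by $a^{-3/4}$.

(ii) For the diameter rule, conventions (a) and (b) are known to end in very different final states \cite{BN17b}. By Theorem \ref{thm:main}, this difference does not show in the window. For the volume rule, freezing continues after the window on smaller and smaller scales \cite{BKN18}, and the theorem does not describe that stage. It does not cover forest fires ignited by lightning either.

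(iii) Theorem \ref{thm:main} does not follow from the convergence of $\Omega_\eta$ by continuity. After a freezing, what matters is connectivity in the complement of a fractal set produced by the process itself. The dynamics is not monotone, and for $\lambda>0$ influence could arrive from infinity. We contract the clusters present at an early time, and bound the expected number of {\em all} self-avoiding paths between large vertices of the contracted graph (Lemma \ref{lem:routes}). That bound covers every possible history at once. It gives both the locality of the process and a reduction to a finite graph.

(iv) The description of near-critical percolation by a network of pivotal sites comes from \cite{CFN06,GPS18a}. Multi-scale counting of the kind used in Lemma \ref{lem:routes} appears in \cite{K14,KMS15}. Our use of four arms on lines, and of six arms, to extract information from quad crossings follows ideas in \cite{SS11,GPS13}.}

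\medskip
Combined with the result of Kiss, Theorem \ref{thm:main} describes his process up to the end. In the next statement $C_\eta$ is the final cluster of the origin.

\begin{theorem}\label{thm:final}
Consider the process of \cite{K15}, that is, convention (a) with the $L^\infty$ diameter used there, $\theta=1$ and $\eta=1/N$. Then Theorem \ref{thm:main} holds without the restriction $\lambda\le K$ on test functions. The union $\mathbb F$ of the frozen sets of $\Phi$ is a.s.\ closed, has zero area and does not contain $0$. If $U$ is the component of $0$ in $\mathbb R^2\setminus\mathbb F$, then, jointly with this convergence,
\[
 \Big(C_\eta,\ \tfrac{\sqrt3}{2}\eta^2|C_\eta|\Big)\longrightarrow\big(\overline U,\ \mathrm{area}(U)\big)\qquad\text{in law}.
\]
\end{theorem}
In lattice units, the diameter of the final cluster divided by $N$, and its number of sites divided by $N^2$, thus have limit laws on $(0,\infty)$.

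\section{Notation and Preliminaries}

\subsection{Preliminaries}
We write $B(z,r)$ for the Euclidean ball, $\diam$ for the Euclidean diameter, and $\Lambda_R(z)=z+\Lambda_R$. For $j=1,4,6$, let $\pi_j(r,s)$ be the critical probability that $B(0,s)\setminus B(0,r)$ is crossed by, respectively, an open arm, four alternating arms, or six disjoint arms not all of the same colour.

Most statements involve two times $b<0<K$ and a radius $R$. Constants $c,C$ may depend on these but not on $\eta$, which is always taken small. The clusters of $X_b$ are called {\em pieces}. An event holds {\em with high probability (w.h.p.) as $\rho\to0$} if $\lim_{\rho\to0}\liminf_{\eta\to0}$ of its probability is $1$, and similarly for other parameters.

Theorems \ref{thm:arms}--\ref{thm:kiss} collect what we take from the literature.

\begin{theorem}\textbf{(\cite{Ke87,LSW02,SW01}; see \cite{N08,W09} and \cite[Section 2]{GPS18b})}\label{thm:arms}
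\begin{enumerate}[(i)]
\item The $\pi_j$ are quasi-multiplicative. For each $\varepsilon>0$,
\[
c_\varepsilon(r/s)^{\alpha_j+\varepsilon}\le\pi_j(r,s)\le C_\varepsilon(r/s)^{\alpha_j-\varepsilon},\qquad \alpha_1=\tfrac5{48},\quad\alpha_4=\tfrac54,\quad\alpha_6=\tfrac{35}{12}.
\]
\item At scales up to $R$ and for $\lambda\in[b,K]$, the configuration $X_\lambda$ satisfies the RSW bounds and its arm probabilities are comparable to the $\pi_j$. The upper bounds remain true if open arms are only required to lie in $X_K$, and closed arms to avoid $X_b$.
\item For $\rho\le1$, the probability that $0$ is connected to distance $\rho$ in $X_K$ but not in $X_b$ is at most $C\pi_1(\rho)\rho^2\pi_4(\rho)/\pi_4(1)\le C\rho^{1/2}\pi_1(\rho)$.
\item For fixed $R$ and $\ell$, w.h.p.\ as $b\to-\infty$ all pieces meeting $\Lambda_R$ have diameter less than $\ell$.
\end{enumerate}
\end{theorem}

Curves are given the uniform metric modulo reparametrization. The hypotheses of the next result follow from RSW and the BK inequality.

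\begin{theorem}\textbf{(\cite{AB99})}\label{thm:AB}
For each $\varepsilon>0$ there is a compact set of curves which, with probability at least $1-\varepsilon$ for all small $\eta$, contains every self-avoiding path of $X_K\cap\Lambda_R$.
\end{theorem}

A configuration is viewed as an element of the quad-crossing space of \cite{SS11}. We need just one property of its topology. Let $h$ be a homeomorphism of the plane, and $Q_a=h([a,1-a]\times[-a,a])$ for small $a>0$. For a convergent sequence of configurations, and crossings from left to right,
\begin{equation}\label{eq:quad}
 Q_a\text{ is crossed infinitely often}\quad\Longrightarrow\quad Q_{2a}\text{ is eventually crossed}.
\end{equation}
For a square $Q$, let $\mu^Q_\eta$ be the measure giving mass $v_\eta$ to each site of $Q$ that is connected in $X_0$ to the boundary of the concentric square three times as large.

\begin{theorem}\textbf{(\cite{GPS18a}; \cite{GPS13} Prop.\ 4.9, Thm.\ 5.1)}\label{thm:GPS}
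As $\eta\to0$, the process $\Omega_\eta$ converges in law, in the Skorokhod topology, to a process $\Omega$ which is a.s.\ continuous at each fixed time. Jointly with this, each $\mu^Q_\eta$ converges to a measurable function $\mu^Q$ of $\Omega(0)$. Further, $w_{a\eta}/w_\eta\to a^{3/4}$ and $v_{a\eta}/v_\eta\to a^{91/48}$ for all $a>0$.
\end{theorem}
(For $\lambda<0$ our parametrization differs from that of \cite{GPS18a} by a time change that tends to the identity.)

\begin{theorem}\textbf{(\cite{K15})}\label{thm:kiss}
In the setting of Theorem \ref{thm:final}, for fixed $R$, w.h.p.\ as $K\to\infty$ no cluster meeting $\Lambda_R$ freezes after time $K$.
\end{theorem}

The following volume estimates are routine.

\begin{lemma}\label{lem:vol}
Fix $\ell,\varepsilon>0$. The following hold w.h.p.\ as $\rho\to0$.
\begin{enumerate}[(i)]
\item Every connected subset of $X_K$ that meets $\Lambda_R$ and has diameter at most $\rho$ has volume at most $\varepsilon$.
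\item The sites of $\Lambda_R$ that are connected in $X_K$ to distance $\ell$, but do not lie in a piece of diameter at least $\rho$, have total volume at most $\varepsilon$.
\item The sites of $\Lambda_R$ that lie in a piece of diameter at least $\ell$, and within distance $\rho$ of another such piece, have total volume at most $\varepsilon$.
\item Every piece that meets $\Lambda_R$ and has diameter at least $\ell$ has volume at least $\rho$.
\end{enumerate}
\end{lemma}
\proof (i) Each such set lies in one of $C\rho^{-2}$ squares of side $3\rho$. In one square, the second moment of the largest connected volume is at most
\[
 Cv_\eta^2\sum_{x,y}\pi_1(|x-y|/3)^2\le C\big(\rho^2\pi_1(\rho)/\pi_1(1)\big)^2\le C\rho^3 .
\]
So the claim fails with probability at most $C\rho/\varepsilon^2$.

(ii), (iii) A given site is counted in (ii) with probability at most $C\rho^{1/2}\pi_1(\rho)\pi_1(2\rho,\ell)$, and in (iii) with probability at most $C\pi_1(\rho)\pi_4(2\rho,\ell/3)$. Both expected volumes are therefore $O(\rho^{1/2})$.

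(iv) This is the argument of \cite[Lemmas 9 and 10]{BC13}. Each piece in question crosses one of finitely many rectangles, say horizontally. It then contains one of the successive disjoint lowest crossings of that rectangle, whose number is tight by BK. Condition on one of these crossings; the configuration above it is unexplored. Take $m$ disjoint vertical strips of width $c\ell/m$ across the rectangle. By RSW, FKG and the second moment bound above, in each strip the crossing is connected to a set of volume at least $c(m,\ell)>0$ with probability at least $c$, independently. The probability that all strips fail is at most $(1-c)^m$. \qed

\subsection{Long routes have few joints}
Fix $b,K,R$. A {\em joint} is a site of $\Lambda_R$ whose clock rings in $(b,K]$. It may or may not belong to $X_b$. The set of joints is independent of $X_b$, and contains each site of $\Lambda_R$ independently with probability $q\le Cw_\eta$.

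Let $G$ be the graph whose vertices are the pieces and the joints, two vertices being adjacent if they intersect or contain neighbouring sites. Two pieces are never adjacent. The diameter of a subgraph is that of the union of its vertices. A {\em route} is a self-avoiding path in $G$. For $\ell\ge2\eta$, a route is {\em $\ell$-anchored} if both its ends are pieces of diameter at least $\ell$. For $\ell<2\eta$ we call every route $\ell$-anchored.

Let $\mathcal W_\ell$ be the collection of non-empty sets that occur as the set of joints of an $\ell$-anchored route. For a finite set $W$, let $\mathrm{sep}(W)$ be the minimum of $1$ and the distances between distinct points of $W$.

\begin{lemma}\label{lem:routes}
There is a constant $C$ such that, for all $\ell\in(0,1/2]$,
\[
 \E\Big[\sum_{W\in\mathcal W_\ell}2^{|W|}\,\mathrm{sep}(W)^{-1/4}\Big]\le C\ell^{-C}.
\]
\end{lemma}
\proof Fix a set $W$ of $k$ sites of $\Lambda_R$. Order it as $x_1,\dots,x_k$, in some deterministic way, so that $x_i$ is a point of $W$ farthest from $\{x_1,\dots,x_{i-1}\}$. Call this distance $d_i$, with $d_1=\infty$. Then $d_1\ge d_2\ge\cdots$ and
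\begin{equation}\label{eq:net}
 |x_i-x_l|\ge\min(d_i,d_l)\qquad(i\ne l).
\end{equation}
Moreover, for every $s>0$, each point of $W$ is at distance less than $s$ from $W(s):=\{x_i:d_i\ge s\}$. Put $s_j=2^j\eta$. We first show that
\begin{equation}\label{eq:oneW}
 \prob(W\in\mathcal W_\ell)\le\ell^{-C}\prod_{i=1}^k Cq\,\pi_4(d_i\wedge1).
\end{equation}
At the cost of a factor $k^2$, we prescribe the first and the last joint of the route.

Consider the pairs $(i,j)$ with $j\ge5$ and $100s_j\le d_i\wedge1$. To each of them attach the annulus $B(x_i,2s_j)\setminus B(x_i,s_j)$. We discard $(i,j)$ in either of two cases:
\begin{enumerate}[(1)]
\item the distance from $x_i$ to some point of $W$ lies in $[s_j/8,16s_j]$;
\item $s_j\ge\ell/100$, and $B(x_i,16s_j)$ contains the first or the last joint.
\end{enumerate}
In case (1) there is an $x_l\in W(s_j/16)$ with $l\neq i$ and $|x_l-x_i|<17s_j$. By \eqref{eq:net}, $s_j/16\le d_l<17s_j$. A given $l$ allows at most nine values of $j$, and for each of them, by \eqref{eq:net}, at most one $i$. So at most $9k$ pairs fall under (1). Case (2) concerns at most two pairs for each $j$, hence at most $C\log(1/\ell)$ pairs in all.

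The remaining annuli are disjoint. Indeed, suppose that those of $(i,j)$ and $(l,j')$ intersect, with $i\ne l$ and $j\ge j'$. Then $|x_i-x_l|\le4s_j$, so $|x_i-x_l|<s_j/8$ because $(i,j)$ was kept. Also $|x_i-x_l|\ge100s_{j'}$ by \eqref{eq:net}. The second annulus then lies inside $B(x_i,s_j/2)$, a contradiction.

For fixed $i$, merge each maximal run $j,\dots,j'$ of remaining indices into one annulus $A$. Suppose that $W$ is the set of joints of an $\ell$-anchored route with the prescribed first and last joint, and split the route at $x_i$. Each half leaves $B(x_i,2s_{j'})$: either its extreme joint lies outside $B(x_i,16s_{j'})$, or $s_{j'}<\ell/100$ and it ends in a piece of diameter at least $\ell$. Since $A$ contains no point of $W$, each half crosses $A$ within a single piece. The two pieces are distinct clusters of $X_b$. Hence $X_b$ has four alternating arms across $A$.

These arm events are independent of each other and of the joints. By quasi-multiplicativity, each discarded pair costs only a constant factor. This proves \eqref{eq:oneW}.

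It remains to sum over $W$. Note that $\mathrm{sep}(W)^{-1/4}\le\prod_i(d_i\wedge1)^{-1/4}$. Let $J$ be the largest index with $s_J\le1$. Write $n_j=|W(s_j)|$, $k_J=n_J$, and $k_j=n_j-n_{j+1}$ for $0\le j<J$. There are at most $(C4^J)^{k_J}/k_J!$ choices for $W(s_J)$. Given $W(s_{j+1})$, there are at most $(C4^jn_{j+1})^{k_j}/k_j!$ choices for $W(s_j)$. By Theorem \ref{thm:arms}(i),
\[
 q\,4^j\pi_4(s_j)\,s_j^{-1/4}\le Cs_j^{7/4}\pi_4(s_j)/\pi_4(1)\le Cs_j^{1/4}.
\]
So, with $a_j=Cs_j^{1/4}$, the expectation in the lemma is at most
\[
 \ell^{-C}\sum_{k_0,\dots,k_J\ge0}\frac{a_J^{k_J}}{k_J!}\prod_{j<J}\frac{(a_jn_{j+1})^{k_j}}{k_j!}.
\]
Define $y_0=1$ and $y_{j+1}=y_je^{a_jy_j}$. Then
\[
 \sum_{k_j\geq0}y_j^{n_{j+1}+k_j}\frac{(a_jn_{j+1})^{k_j}}{k_j!}=y_{j+1}^{n_{j+1}} .
\]
Summing successively over $k_0,k_1,\dots,k_J$ gives $\ell^{-C}e^{a_Jy_J}$. Since $\sum_{j:s_j\le s}a_j\le Cs^{1/4}$, we have $y_j\le2$ as long as $s_j$ is below a small constant. Only a bounded number of indices remain, so $y_J$ is bounded uniformly in $\eta$. \qed

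\begin{corollary}\label{cor:routes}
\begin{enumerate}[(i)]
\item W.h.p.\ as $\ell\to0$, every connected subgraph of $G$ of diameter at least $\ell$ contains a piece of diameter at least $\ell^2$.
\item Fix $\ell$. W.h.p.\ as $\rho\to0$, at most $1/\rho$ joints lie on $\ell$-anchored routes, and any two joints on the same such route are at least $\rho$ apart. Moreover, each of these joints rings only once in $(b,K]$, and their ringing times differ by at least $\rho$ from each other and from $b$ and $K$.
\end{enumerate}
\end{corollary}
\proof Given $G$, the joints have independent ringing times. These are asymptotically uniform on $(b,K]$, and a second ring has probability $O(w_\eta)$. So (ii) follows from Lemma \ref{lem:routes} and Markov's inequality.

For (i) put $\ell_i=\ell^{2^i}$. Outside an event of probability at most $\sum_iC\ell_i^{-4C}2^{-1/(10\ell_i)}$, which tends to $0$ with $\ell$, every $\ell_{i+2}$-anchored route has fewer than $1/(10\ell_i)$ joints, for all $i\ge0$. We then show, by downward induction on the $i$ with $\ell_{i+1}\ge2\eta$, that every route of diameter at least $\ell_i$ contains a piece of diameter at least $\ell_{i+1}$.

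Take a counterexample, shortened so that its two ends contain points at distance at least $\ell_i$. If $\ell_{i+2}<2\eta$, it is itself $\ell_{i+2}$-anchored. Otherwise consider its shortest initial and final segments of diameter at least $\ell_{i+1}$. They have diameter at most $3\ell_{i+1}$, and by induction each contains a piece of diameter at least $\ell_{i+2}$. In both cases we get an $\ell_{i+2}$-anchored route of diameter at least $\ell_i/2$, all of whose vertices have diameter less than $\ell_i^2$. It has at least $1/(4\ell_i)$ vertices, hence at least $1/(10\ell_i)$ joints, a contradiction. The case $i=0$ gives (i). \qed

The graph $G$ is related to the dynamics as follows. Suppose that all pieces meeting $\Lambda_{R+1}$ have size less than $\theta$. Then nothing freezes in them up to time $b$, so they are fully occupied at that time. Each of them stays {\em intact} until it freezes as a whole. Consequently, under all three conventions,
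\begin{equation}\label{eq:intact}
 \text{during $[b,K]$, every occupied site of $\Lambda_R$ is a joint or lies in an intact piece.}
\end{equation}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:final}}

\subsection{Distant clocks have no influence}
Note that frozen sites do not count as occupied, so occupied clusters have size less than $\theta$.

\begin{proposition}\label{prop:local}
Fix $K$, $R_0$ and $k$. W.h.p.\ as $R\to\infty$ the following holds, for all $\theta\in[1/k,k]$ and all three conventions. Deleting any set of rings outside $\Lambda_R$ does not change the freezings up to time $K$ that meet $\Lambda_{R_0}$.
\end{proposition}
\proof All events below are defined by the clocks in a bounded region, and their consequences hold whatever the other clocks do. Let $\varepsilon_0$ be a small absolute constant, suitable for the two Peierls arguments.

{\em Step 1. There are $M\ge10$ and an event of probability at least $1-\varepsilon_0$, depending on the clocks in $\Lambda_{5M}$, on which $\Lambda_{4M}$ contains no occupied path of diameter at least $M$ at any time up to $K$.}

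For the diameter rule this is trivial. For the volume rule, call $z\in\mathbb Z^2$ good if
\begin{itemize}
\item all pieces meeting $\Lambda_4(z)$ have diameter less than $1/10$ and size less than $1/k$;
\item the conclusion of Corollary \ref{cor:routes}(i) holds for the joints in $\Lambda_3(z)$;
\item all pieces meeting $\Lambda_4(z)$ with diameter at least $\ell^2$ have volume at least $\rho$.
\end{itemize}
This depends on the clocks in $\Lambda_5(z)$. Choose $b$, then $\ell$, then $\rho$, so that its probability is at least $1-\varepsilon_0$; this is possible by Theorem \ref{thm:arms}(iv), Corollary \ref{cor:routes} and Lemma \ref{lem:vol}(i),(iv).

If $z$ is good, an occupied path of diameter at least $M$ cannot meet $\Lambda_1(z)$ before time $b$. If it does so later, then by \eqref{eq:intact} its cluster contains a piece of volume at least $\rho$ inside $\Lambda_5(z)$. By a Peierls argument, w.h.p.\ as $M\to\infty$ every path in $\Lambda_{4M}$ of diameter at least $M$ meets $\Lambda_1(z)$ for at least $cM$ good points $z$ with disjoint boxes $\Lambda_5(z)$. It suffices to take $M$ large with $cM\rho>k$.

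{\em Step 2.} For times $-\infty=\lambda_0<\lambda_1<\dots<\lambda_m=K$, let $Z_i$ be the set of sites that are occupied at time $\lambda_i$ or ring in $(\lambda_i,\lambda_{i+1}]$. {\em These times can be chosen, independently of $\eta$, so that for each $i$ there is an event of probability at least $1-4\varepsilon_0$, depending on the clocks in $\Lambda_{5M}$, on which no path in $Z_i$ crosses $\Lambda_{3M}\setminus\Lambda_M$.}

We require the event of Step 1 and three more events, each of probability at least $1-\varepsilon_0$. First, choose a new $b=\lambda_1$ so that all pieces meeting $\Lambda_{4M}$ have diameter less than $1/10$ and size less than $1/k$. This settles $i=0$. Second, form $G$ with the joints in $\Lambda_{3M}$, and choose $\ell<1/10$ so that the conclusion of Corollary \ref{cor:routes}(i) holds. Third, take the intervals so short that, for given $i\geq1$, no joint on an $\ell^2$-anchored route rings in $(\lambda_i,\lambda_{i+1}]$. This is possible because the expected number of such joints is bounded.

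By \eqref{eq:intact}, a crossing in $Z_i$ yields a crossing route made of joints in $Z_i$ and of pieces intact at time $\lambda_i$. Within distance $1/4$ of either end it has a piece of diameter at least $\ell^2$. No joint between these two pieces rings in $(\lambda_i,\lambda_{i+1}]$. So this part of the route was entirely occupied at time $\lambda_i$. Its diameter exceeds $M$, contradicting Step 1.

{\em Step 3.} Apply a Peierls argument to the translates of these events by $M\mathbb Z^2$. For every $r$, w.h.p.\ as $r'\to\infty$, the clocks in $\Lambda_{r'+10M}$ guarantee that all clusters of $Z_i$ meeting $\Lambda_{r+1}$ lie in $\Lambda_{r'-1}$. Distinct clusters of $Z_i$ do not interact during $(\lambda_i,\lambda_{i+1}]$. Hence the evolution in $\Lambda_r$ during that interval, including the freezings that meet $\Lambda_r$, is determined by the state at time $\lambda_i$ and the clocks in $\Lambda_{r'}$. Use this for $i=m-1,\dots,0$, starting from $r=R_0$. Since the initial state is deterministic, the proposition follows. \qed

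\subsection{The limiting graph}
We now turn the estimates into properties of deterministic sequences. Let $\mathcal L$ be the union of the horizontal and vertical lines with a rational coordinate. Consider a sequence of clock configurations with meshes $\eta_n\to0$. We call it {\em tame with limit $\Omega$} if $\Omega_{\eta_n}\to\Omega$, if $\Omega$ is continuous at rational times, if $\mu^Q_{\eta_n}\to\mu^Q$ for all rational squares, and if (T1)--(T4) below hold. These conditions are imposed for all integers $b<0<K$ and $R,R_0,k\ge1$, and all small rational $\ell,\varepsilon>0$. Each is required for all large $n$, with auxiliary constants that do not depend on $n$.
\begin{enumerate}[(T1)]
\item The self-avoiding paths of $X_K\cap\Lambda_R$ lie in a compact set of curves. The pieces meeting $\Lambda_R$ have bounded diameter, and boundedly many of them have diameter at least $\ell$.
\item For some $\rho>0$, no annulus $B(z,\ell)\setminus B(z,\rho)$ with $z\in\Lambda_R$ has six disjoint arms that are not all of the same colour. For each line of $\mathcal L$ and some $\rho>0$, no such annulus centred on that line has four alternating arms. Here open arms lie in $X_K$ and closed arms avoid $X_b$.
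\item For some $\rho>0$, the conclusions of Lemma \ref{lem:vol} and Corollary \ref{cor:routes}(ii) hold, and every connected subgraph of $G$ of diameter at least $\ell$ contains a piece of diameter at least $\rho$.
\item The conclusion of Proposition \ref{prop:local} holds for some radius. For some $b'<0$, all clusters of $X_{b'}$ meeting $\Lambda_R$ have diameter less than $\ell$.
\end{enumerate}
Two tame sequences with the same limit can be interleaved to form a tame sequence. Thus {\em whenever a quantity converges along every tame sequence with limit $\Omega$, its limit depends on $\Omega$ only.}

\begin{lemma}\label{lem:tame}
Every sequence of meshes tending to $0$ has a subsequence along which the clocks can be coupled, on a standard probability space, so as to be a.s.\ tame.
\end{lemma}
\proof There are countably many conditions. Each asks that, for some $m$, a certain event $E_n^m$ holds for all large $n$, where $\lim_m\liminf_n\prob(E_n^m)=1$. For (T1) this limit follows from Theorem \ref{thm:AB}, RSW and BK. For (T2) it follows from union bounds, as $\alpha_6>2$ and $\alpha_4>1$. The other cases were treated above. Take a subsequence along which $\Omega_{\eta_n}$, the measures $\mu^Q_{\eta_n}$ and the indicators of all these events converge jointly in law. Apply Skorokhod's representation, and sample the clocks conditionally on these variables. Almost surely, for each condition, the limiting indicator equals $1$ for some $m$. \qed

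In the rest of this subsection and in the next we fix a tame sequence. A sequence of sets is {\em macroscopic} if their diameters are bounded away from $0$. From (T2) we get the following gluing property, for every fixed $\lambda$.
\begin{enumerate}
\item[(G)] If two macroscopic connected subsets of $X_\lambda$ come within $o(1)$ of a point $z\in\mathcal L$, then they are joined by a path of $X_\lambda$ within $o(1)$ of $z$.
\end{enumerate}
It also follows from (T2) that no joint is adjacent to three distinct macroscopic pieces.

\begin{lemma}\label{lem:transfer}
Let $\lambda$ be rational, $D$ a closed disc and $x\ne y$. Suppose that along a subsequence there are paths in $X_\lambda\cap D$ whose endpoints tend to $x$ and $y$. Then along the whole sequence there are paths in $X_\lambda$, within $o(1)$ of $D$, whose endpoints tend to $x$ and $y$.
\end{lemma}
\proof Let $\Gamma$ be the set of curves in $D$ from $x$ to $y$ that are subsequential limits of self-avoiding paths of $X_\lambda$. By (T1) it is non-empty and compact. We show that it contains a simple arc.

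Enumerate the pairs of open rational discs with disjoint closures. Let $N_i(\gamma)<\infty$ be the maximal length of a sequence of visits of $\gamma$ that alternate between the discs of the $i$-th pair. The function $\Psi=\sum_i2^{-i}N_i/(1+N_i)$ is lower semicontinuous, so it has a minimizer $\gamma\in\Gamma$. Suppose that $\gamma(s)=\gamma(t)=z$ and that $\gamma$ is not constant on $[s,t]$. Erasing this loop gives a curve $\gamma'$. No $N_i$ increases, and $N_i$ decreases if one disc contains $z$ and the other contains another point of the loop. Hence $\Psi(\gamma')<\Psi(\gamma)$.

Let $\gamma_n\to\gamma$ be self-avoiding open paths. If $\gamma$ is constant before $s$ or after $t$, then $\gamma'$ is a limit of subpaths of $\gamma_n$. Otherwise $\gamma_n$ provides four disjoint macroscopic open arms at $z$. Then $\gamma_n(s)$ and $\gamma_n(t)$ are joined by an open path within $o(1)$ of $z$, since otherwise there would also be two closed arms, contrary to (T2). In both cases $\gamma'$ is a limit of open paths, possibly not self-avoiding. A subsequential limit $\gamma''\in\Gamma$ of their loop-erasures satisfies $N_i(\gamma'')\le N_i(\gamma')$ for all $i$. This contradicts minimality.

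So $\gamma$ is a simple arc. By the Schoenflies theorem it equals $h([0,1]\times\{0\})$ for a homeomorphism $h$ of the plane. For each small $a$ the quad $Q_a$ is crossed infinitely often. By \eqref{eq:quad}, $Q_{2a}$ is eventually crossed. Now let $a\to0$ slowly. \qed

Fix $b,K,R$. A {\em limit piece} is a compact set of positive diameter that is the limit of pieces along some subsequence.

\begin{lemma}\label{lem:graph}
\begin{enumerate}[(i)]
\item For each limit piece $A$ there are pieces $A_n\to A$ along the whole sequence, and they are unique for large $n$. Distinct limit pieces have no common point on $\mathcal L$.
\item $\vol(A_n)$ converges to a limit $\vol(A)$.
\item For $A\ne A'$, let $T_n(A,A')$ be the first time in $(b,K]$ at which a joint adjacent to both $A_n$ and $A'_n$ rings, or $\infty$ if there is none. Then $T_n(A,A')$ converges to a limit $T(A,A')\in(b,K)\cup\{\infty\}$. The finite limits are distinct for distinct pairs.
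\end{enumerate}
\end{lemma}
\proof (i) Since $A$ is a continuum with more than one point, $A\cap\mathcal L$ is dense in $A$. Fix $x\in A\cap\mathcal L$. For any other $y\in A$, Lemma \ref{lem:transfer} gives, along the whole sequence, pieces that approach both $x$ and $y$. By (G), a macroscopic piece approaching $x$ is unique for large $n$; call it $A_n$. Then every subsequential limit $A^*$ of $A_n$ contains $A$. The same argument with $A$ and $A^*$ exchanged gives $A^*\subset A$. The remaining claims follow from (G).

(ii) Tile a bounded neighbourhood of $A$ by rational squares of side less than $\diam(A)/10$. Let $\nu_n$ be the sum of the corresponding measures $\mu^Q_{\eta_n}$, and $\nu$ its limit. Sites on the boundaries of the squares have negligible volume. As $X_b\subset X_0$, every site of $A_n$ is counted by $\nu_n$, so $\limsup\vol(A_n)\le\nu(A)$.

Conversely, by Lemma \ref{lem:vol}(ii), all but $\varepsilon$ of the mass of $\nu_n$ lies on pieces of diameter at least some $\ell>0$. By Lemma \ref{lem:vol}(iii), those pieces other than $A_n$ have mass at most $\varepsilon$ in a small open neighbourhood of $A$. Hence $\liminf\vol(A_n)\ge\nu(A)-2\varepsilon$.

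(iii) Suppose that along a subsequence $T_n(A,A')\to T<\infty$, and that the corresponding joints tend to $z$. By (T3), $T\in(b,K)$. Since $z\in A\cap A'$, it is not on $\mathcal L$, so it lies in the interior of $\Lambda_R$. Take a rational $\lambda\in(T,K)$ and a small $r>0$. Follow $A_n$ and $A'_n$ from the joint to the boundary of a rational square around $z$ inside $B(z,r)$. Along a further subsequence this gives paths in $X_\lambda\cap B(z,r)$ with endpoints tending to some $x\in A\cap\mathcal L$ and $y\in A'\cap\mathcal L$. By (i), $x\ne y$.

Lemma \ref{lem:transfer}, and (G) at $x$ and at $y$, now show that for {\em all} large $n$ the pieces $A_n$ and $A'_n$ are joined in $X_\lambda\cap B(z,2r)$. So there is a route between them whose joints lie in $B(z,2r)$ and ring by time $\lambda$. If $r$ is small enough, (T3) implies that this route has only one joint. Hence $\limsup T_n\le\lambda$ along the whole sequence. Letting $\lambda\downarrow T$ proves convergence. Distinct pairs use distinct joints, so their limits are distinct by (T3). \qed

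Let $G_\infty$ be the graph whose vertices are the limit pieces, with an edge between $A$ and $A'$ if $T(A,A')<\infty$. We call $T(A,A')$ the time of this edge. By (T1) the graph is countable. By (T3), a route between macroscopic pieces alternates between joints and macroscopic pieces, and only boundedly many joints are involved. Hence any two vertices of $G_\infty$ are joined by only finitely many self-avoiding paths. For large $n$, these paths are exactly the sequences of pieces visited by the routes between the corresponding lattice pieces.

\subsection{Convergence along tame sequences}
Let $\mathcal A$ be a finite set of limit pieces, $A\in\mathcal A$ and $\lambda\in[b,K]$. Consider the limit pieces that can be reached from $A$ along edges with time at most $\lambda$, without visiting another member of $\mathcal A$. Let $A(\lambda)$ be the closure of their union, and give it as volume the sum of their volumes. Define $A(\lambda-)$ in the same way, with times less than $\lambda$. For $I\subset\mathcal A$, let $s_I(\lambda)$ and $s_I(\lambda-)$ be the sizes of the unions of these sets over $A\in I$.

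Let $\Sigma$ be the set of all numbers $s_I(\lambda)$ and $s_I(\lambda-)$ with $\lambda$ rational or an edge time, over all $I\subset\mathcal A$ and all integers $b,K,R$. This set is countable. By Lemma \ref{lem:graph} and interleaving, it depends only on $\Omega$.

\begin{proposition}\label{prop:det}
Consider a tame sequence, thresholds $\theta_n\to\theta\in(0,\infty)\setminus\Sigma$, and for each $n$ any of the three conventions. Then $\Phi_{\eta_n}$ converges.
\end{proposition}
\proof Fix $K$ and $R_0$, and consider the freezings up to time $K$ that meet $\Lambda_{R_0}$. Throughout, $n$ is large. Take $R>R_0$ as in Proposition \ref{prop:local}. By (T3) and (T4), take $b$ such that all pieces meeting $\Lambda_{R+1}$ have diameter less than $1$ and size less than $\theta/2$. We may delete all rings after time $b$ outside $\Lambda_R$. The evolution during $(b,K]$ then takes place on $G$, and vertices interact only along its edges. It suffices to show that the list of freezings in $(b,K]$ converges.

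{\em Step 1: the core.} Choose $\ell$ such that connected subsets of $X_K$ meeting $\Lambda_{R+1}$ with diameter at most $\ell$ have size less than $\theta/2$. Choose $\rho$ such that connected subgraphs of $G$ of diameter at least $\ell$ contain a piece of diameter at least $\rho$. Let $\mathcal A_0$ be the finite set of limit pieces that meet $\Lambda_R$ and have diameter at least $\rho$.

The {\em core} consists of the pieces $A_n$, $A\in\mathcal A_0$, and all vertices on routes between them. Its pieces are the $A_n$ with $A$ in a finite set $\mathcal A$ that does not depend on $n$. It has boundedly many joints. Each of them is adjacent to exactly two core pieces, lies outside $X_b$, and rings once.

We call the components of the rest of $G$ {\em bushes}. Add a vertex $*$ adjacent to the $A_n$, $A\in\mathcal A_0$. The core together with $*$ is then the union of the blocks (maximal $2$-connected subgraphs, or bridges) containing $*$. So a path between two distinct core vertices, with no interior vertex in the core, lies on a cycle through $*$. It follows that every bush is adjacent to at most one core vertex. It also follows, by (T3), that no two core joints are adjacent.

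A bush without joints is a single piece, which does not change unless it is adjacent to a core joint. Every bush that contains or is adjacent to a joint has no piece of diameter at least $\rho$. Its size is thus less than $\theta/2$, and it cannot freeze on its own.

Bushes adjacent to a core joint have diameter $o(1)$. Otherwise such a bush would contain a macroscopic piece, and the route from that piece through the joint to a core piece would give the joint a third macroscopic neighbour. So, by Lemma \ref{lem:vol}(i), the core joints and their bushes contribute $o(1)$ to any cluster, both in Hausdorff distance and in volume.

{\em Step 2: growth of a core piece.} For $A\in\mathcal A$, let $A_n(\lambda)$ be the union of $A_n$ and of everything connected to it, within its bushes, by pieces and by joints that have rung by time $\lambda$. Nothing in these bushes freezes or is removed as long as $A_n$ is intact. Let $\lambda_n\to\lambda$. We claim that, in Hausdorff distance and in volume,
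\begin{equation}\label{eq:growth}
 A_n(\lambda_n)\to
 \begin{cases}
 A(\lambda-)&\text{if $\lambda=T(e)$ for an edge $e$, and $\lambda_n<T_n(e)$ for all $n$},\\
 A(\lambda)&\text{if $\lambda=T(e)$ for an edge $e$, and $\lambda_n\ge T_n(e)$ for all $n$},\\
 A(\lambda)&\text{if $\lambda$ is not an edge time}.
 \end{cases}
\end{equation}
Indeed, whether a given macroscopic piece belongs to $A_n(\lambda_n)$ is decided by finitely many paths of $G_\infty$. By Lemma \ref{lem:graph}(iii), the answer eventually agrees with that for the claimed limit. Further, by (T3), for each $\varepsilon$ there is $\rho'>0$ such that the pieces of diameter at least $\rho'$ in $A_n(\lambda_n)$ are $\varepsilon$-dense in it and carry all but $\varepsilon$ of its volume. There are boundedly many of them, so \eqref{eq:growth} follows from Lemma \ref{lem:graph}(i),(ii).

Taking $\lambda_n\to\lambda$ slowly from either side, we see that $s_I$ is right-continuous with left limits $s_I(\lambda-)$. It does not jump at the time of an edge between two members of $\mathcal A$. We call such edges {\em core edges}.

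{\em Step 3: the finite system.} At each time, the intact core pieces are divided into groups according to their occupied clusters. By Step 1, the cluster of a group $I$ at time $\lambda$ is $\bigcup_{A\in I}A_n(\lambda)$, up to a uniform error $o(1)$. Only clusters of groups can freeze. At time $T_n(A,A')$ the groups of $A$ and $A'$ merge if both pieces are intact, and groups merge in no other way. This description is the same for the three conventions.

Suppose that a group $I$ is formed at a time tending to $T$, where $T$ is $b$ or the time of a core edge. Since $\theta\notin\Sigma$, we have $s_I(T)\ne\theta$. If $s_I(T)>\theta$, the group freezes at once, and the frozen cluster converges by \eqref{eq:growth}.

Suppose that $s_I(T)<\theta$, and consider what the group does if it merges with no other. If $s_I(K)<\theta$, it does not freeze. Otherwise $s_I(K)>\theta$, and we put $\tau=\inf\{\lambda:s_I(\lambda)>\theta\}\in(T,K)$. As $s_I\ne\theta$ at rational times, $s_I<\theta$ before $\tau$ and $s_I>\theta$ after $\tau$. So the freezing time tends to $\tau$.

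If $\tau$ is not an edge time, the frozen cluster converges by \eqref{eq:growth}. If $\tau=T(e)$, then $s_I(\tau-)<\theta<s_I(\tau)$. By \eqref{eq:growth}, the group then freezes exactly at time $T_n(e)$, and again the frozen cluster converges. In this case $e$ is not a core edge, because $s_I$ jumps at $\tau$.

Thus $\tau$ is never the time of a core edge. Whether the group freezes before a given core edge appears is therefore eventually independent of $n$. Induction over the finitely many core edges, in order of their times, shows that the same groups form and freeze for all large $n$. Their freezing times, shapes and volumes converge. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Take one coupling as in Lemma \ref{lem:tame}. The random set $\Sigma$ is countable, so by Fubini's theorem there is a deterministic $\theta_*>0$ with $\theta_*\notin\Sigma$ a.s. Since $\Sigma$ depends only on $\Omega$, the same is true in every such coupling.

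Let $\theta_\eta\to\theta_*$. By Proposition \ref{prop:det} and interleaving, $\Phi_{\eta_n}$ converges a.s.\ in every such coupling to one and the same function $\Phi$ of $\Omega$, whatever the convention. This limit is a random variable on a standard probability space. By Lusin's theorem, $\Phi$ is therefore Borel on a set of full measure. Every sequence of meshes has a subsequence with such a coupling, so the theorem holds for the threshold $\theta_*$.

Now let $\theta_\eta\to\theta$ with $\theta$ arbitrary. Dilate the lattice by a factor $a$, where $a\theta=\theta_*$ for the diameter rule and $a^{91/48}\theta=\theta_*$ for the volume rule. By Theorem \ref{thm:GPS}, this gives the process with mesh $a\eta$ and a threshold tending to $\theta_*$. Times and volumes are multiplied by factors tending to $a^{-3/4}$ and $a^{91/48}$. Apply the case just proved, and undo the dilation. \qed

\noindent\textbf{Remark:} {\it For the volume rule $s_I$ increases only by jumps, so the closure of its range has Lebesgue measure zero. These closures can be added to $\Sigma$ without affecting the proof. Step 3 then shows that a.s.\ every frozen set of $\Phi$ has volume strictly larger than $\theta$. So the overshoot is of the same order as the threshold. This is a dynamic counterpart of \cite[Theorem 2]{BC13}.}

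\subsection{Proof of Theorem \ref{thm:final}}
By Theorem \ref{thm:kiss} we can add one more condition in Lemma \ref{lem:tame}: for each $R$ there is a $K$ such that, for large $n$, no cluster meeting $\Lambda_R$ freezes after time $K$. Work with such a coupling. The convergence of $\Phi_{\eta_n}$ without restriction on the times follows at once. Only finitely many frozen sets meet each box, so $\mathbb F$ is closed. By the one-arm estimate in $X_K$, a fixed point a.s.\ lies in no set frozen by time $K$. Hence $0\notin\mathbb F$, and $\mathbb F$ has zero area.

A compact connected subset of $U$ containing $0$ has a neighbourhood in which, for large $n$, no site is ever removed. All these sites end up occupied. So $C_{\eta_n}$ is not frozen, and eventually contains all sites of any given compact subset of $U$. In particular $U$ is bounded. Since $\partial U\subset\mathbb F$ has zero area, it only remains to exclude that, along a subsequence, there are $y_n\in C_{\eta_n}$ with $y_n\to y\notin\overline U$.

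Suppose there are. Let $\gamma_n\subset C_{\eta_n}$ be a path from $0$ to $y_n$. It contains no frozen site and no neighbour of one. Fix a small $\delta>0$, less than the distance from $\{0,y\}$ to $\partial U$, and let $\varepsilon$ be much smaller than $\delta$. The $\varepsilon$-neighbourhood of $\partial U$ contains a Jordan curve separating $0$ from $y$. For large $n$ we can follow it by a closed chain of frozen sites, with steps of length at most $5\varepsilon$, whose winding numbers around $0$ and $y_n$ differ.

Some consecutive sites $u,u'$ of this chain cannot be joined in $B(u,\delta/2)\setminus\gamma_n$. For otherwise there would be a closed curve with the same winding numbers that avoids $\gamma_n$, and this is impossible because $\gamma_n$ joins $0$ to $y_n$.

Let $F$ and $F'$ be the components of $u$ and $u'$ in the set of frozen sites of $B(u,\delta/3)$. Let $\partial F$ and $\partial F'$ be their outer vertex boundaries within that ball. The sets $F\cup\partial F$ and $F'\cup\partial F'$ are connected and avoid $\gamma_n$, so they are disjoint. There are $b$ and $K$, independent of $\varepsilon$ and $n$, such that all freezings near $U$ happen in $(b,K]$. Then $F$ and $F'$ lie in $X_K$. The sites of $\partial F$ and $\partial F'$ were never occupied, so they avoid $X_b$.

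Both $F$ and $F'$ contain a crossing of $B(u,\delta/4)\setminus B(u,6\varepsilon)$. These crossings divide the annulus into two sectors. In each sector, every path from one crossing to the other meets both $\partial F$ and $\partial F'$. By planar duality, each of these two sets contains a crossing of each sector. We have found two open and four closed arms, all disjoint. For small $\varepsilon$ this contradicts (T2). \qed

\end{document}
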